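\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{convention}{Convention}
\newtheorem*{notation}{Notation}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\unC}{\underline{\C}}
\newcommand{\del}{\partial}
\newcommand{\delb}{\bar\partial}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}

\title[The holonomy inverse problem on Anosov surfaces]{B\"acklund
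transformations and the holonomy inverse problem on Anosov surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the holonomy inverse problem for unitary connections and
Higgs fields of any rank over an oriented Anosov surface. Two such
pairs have the same holonomy traces along closed geodesics exactly
when they are related by finitely many B\"acklund transformations and
a twist by a power of the canonical bundle, and each equivalence class
has a unique normal form. In particular, we find all transparent
pairs. The proof combines dressing by simple factors with a finite
degree theorem for twisted transport equations, which we deduce, with
no hypothesis on the sign of the curvature, from the pseudoconvexity
of the transport twistor space.
\end{abstract}
\maketitle

\section*{Introduction}

A unitary connection over a closed Riemannian manifold attaches a
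number to each closed geodesic: the trace of its holonomy. The
\emph{holonomy inverse problem} asks how much of the connection these
numbers determine when the geodesic flow is Anosov. One may also add a
Higgs field to the equation of parallel transport and put the same
question for the resulting \emph{pair}. On a surface, some information
is certainly lost, since the Levi-Civita connection is
\emph{transparent}: it has trivial holonomy around every closed
geodesic. The problem is therefore to find all the pairs with given
traces.

The study of transparent connections over negatively curved surfaces
is due to Paternain \cite{Pat09}. He showed that transparent
$\mathrm{SU}(2)$-connections \cite{Pat11} and transparent
$\mathrm{SO}(3)$-pairs \cite{Pat12} on such surfaces all arise from the
trivial one by B\"acklund transformations. For general traces,
Ceki\'c--Lefeuvre \cite{CekLef} proved local uniqueness near generic
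connections in dimension at least $3$. They also obtained global
results for flat bundles, for sums of line bundles and, in negative
curvature, for connections of small curvature. To our knowledge, the
transparent pairs of higher rank have not been classified on any
Anosov surface, nor those of rank $2$ on a general one.

The results in negative curvature depend on a \emph{finite degree
theorem}: a smooth solution $u$ of a transport equation
$(\nabla_X+\Phi)u=f$ on the unit circle bundle has a finite Fourier
series in the fibre variable if $f$ does. This goes back to
Guillemin--Kazhdan \cite{GuiKaz80} and was extended to connections and
Higgs fields in \cite{Pat09,Pat12,GuiPatSalUhl16,PatSal23}. On a
general Anosov surface, the scalar equation $Xu=f$ was treated by
Paternain--Salo--Uhlmann \cite{PatSalUhl14} for $f$ of degree $2$ and
by Guillarmou \cite{Gui17} in all degrees. The corresponding statement
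for vector bundles appears to have remained open.

In this paper, we solve the holonomy inverse problem for unitary pairs
of every rank over every oriented Anosov surface. We take our method
from the work of Burstall--Quintino \cite{BurQui14} on constrained
Willmore surfaces, which builds on that of Terng--Uhlenbeck
\cite{TerUhl00}. There, a family of connections depends on a spectral
parameter, with prescribed poles at $0$ and $\infty$, and is
transformed by \emph{dressing gauges}: gauge transformations which
depend on the parameter and preserve this shape. The basic examples
are \emph{simple factors}, which act by scalars on the summands of a
splitting. For us, the spectral parameter is the direction of the
geodesic, and the transport operator of a pair has simple poles at $0$
and $\infty$.

The first obstacle is analytic. Pairs with the same traces are related
by a gauge transformation \cite{CekLef}, but this is only known to be a
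smooth function of the spectral parameter on the unit circle. We show
that it is a Laurent polynomial by proving the finite degree theorem
for all connections and Higgs fields, unitary or not, on all oriented
Anosov surfaces (Theorem~\ref{th:finite}). We work on the transport
twistor space of Bohr--Paternain \cite{BohPat23,BohLefPat24}, a complex
surface whose boundary is the unit circle bundle and which has a
precursor in the work of LeBrun--Mason \cite{LeBMas02}. The new
observation is that the Anosov condition makes this surface strongly
pseudoconvex. Finite degree then becomes an extension theorem of the
kind proved by Kohn--Rossi \cite{KohRos65}.

The second task is to find the right simple factors. Any holomorphic
subbundle provides one, and the resulting B\"acklund transformation,
which extends those of Paternain, exchanges the second fundamental
form of the subbundle with a block of the Higgs field. We choose the
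subbundles from the Harder--Narasimhan filtration. This idea is
familiar from Langton's semistable reduction \cite{Lan75} and from the
treatments \cite{Val88,BurRaw90} of Uhlenbeck's uniton factorisation
\cite{Uhl89}. Here it has an unusually strong outcome. Our spectral
parameter takes values in the tangent bundle, so that a simple factor
shifts slopes by $\kappa=-\chi(M)$. We deduce that every pair can be
dressed to \emph{exactly one} pair with all slopes in $[0,\kappa)$, and
that the traces determine this normal form and nothing more
(Theorem~\ref{th:main}).

We close with some consequences. The traces separate the pairs in an
open dense set, up to gauge. All transparent pairs come from the
trivial one, with a bound on the number of transformations needed and
a sharp lower bound on the total curvature of the non-trivial ones.
Lastly, transparent connections can all be constructed without
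introducing a Higgs field along the way.

\section{Pairs over Anosov surfaces}

\subsection{Anosov surfaces}

Let $M$ be a closed, connected, oriented Riemannian surface with Gauss
curvature $K$, complex structure $J$ and unit circle bundle
$\pi:SM\to M$. At $v\in SM$, let $X$ and $H$ be the horizontal lifts of
$v$ and $Jv$, and let $V$ generate the rotation of the fibres. Then
\begin{equation}\label{eq:structure}
[V,X]=H,\qquad [V,H]=-X,\qquad [X,H]=KV.
\end{equation}

\begin{convention}
All data are smooth unless we say otherwise. Throughout, $M$ is an
\emph{Anosov surface}: the geodesic flow $g_\sigma$, generated by $X$,
is Anosov.
\end{convention}

By \cite{Kli74,Ebe73} (see also \cite{PatSalUhl14}), the stable and
unstable bundles provide continuous functions $r_+>r_-$ on $SM$ which
are differentiable along the flow and solve the Riccati equation
\begin{equation}\label{eq:riccati}
Xr_\pm+r_\pm^2+K=0.
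\end{equation}
We use these to make a strict supersolution of the Jacobi equation.

\begin{lemma}\label{th:h}
There is a smooth function $h>0$ on $SM$ with $X^2h+Kh<0$.
\end{lemma}
\begin{proof}
Set $h_0=(r_+-r_-)^{-1/2}$. From \eqref{eq:riccati},
\begin{equation*}
Xh_0=\tfrac12(r_++r_-)h_0,\qquad
X^2h_0+Kh_0=-\tfrac14(r_+-r_-)^2h_0<0,
\end{equation*}
and $h_0$, $Xh_0$, $X^2h_0$ are continuous. For a standard mollifier
$\rho_\epsilon$ on $\R$, put
$S_\epsilon f=\int\rho_\epsilon(\sigma)f\circ g_\sigma\,d\sigma$. For
$j\leq2$, we have $X^jS_\epsilon h_0=S_\epsilon X^jh_0\to X^jh_0$
uniformly, so we may fix $\epsilon$ such that $S_\epsilon h_0$
satisfies both of the required inequalities. The operators
$X^jS_\epsilon$ are bounded on $C^0(SM)$. We may therefore take
$h=S_\epsilon h_1$ with $h_1$ smooth and uniformly close to $h_0$.
\end{proof}

Dividing by $h$ and integrating gives
$\int_{SM}K<-\int_{SM}(Xh/h)^2$, whence $\chi(M)<0$.

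\begin{notation}
We write $T$ for $(TM,J)$, viewed as a Hermitian line bundle with the
Levi-Civita connection, and $\cK=T^{-1}$ for the canonical bundle. We
set
\begin{equation*}
\kappa=\deg\cK=-\chi(M)>0.
\end{equation*}
\end{notation}

\subsection{Pairs and their holonomy}

\begin{defn}
A \emph{pair} $\bE=(E,\nabla,\Phi)$ is a connection $\nabla$ on a
complex vector bundle $E\to M$ together with a \emph{Higgs field}
$\Phi\in\Gamma\End(E)$. Its \emph{transport operator} is
\begin{equation*}
P=\nabla_X+\Phi,
\end{equation*}
acting on sections of $\pi^*E$. The pair is \emph{unitary} if $E$ is
Hermitian, $\nabla$ is metric and $\Phi^*=-\Phi$. Two unitary pairs are
\emph{isomorphic} if a unitary bundle isomorphism over $M$ identifies
their connections and Higgs fields.
\end{defn}

We always give $E$ the holomorphic structure $\nabla^{0,1}$. The
\emph{trivial pair} of rank $n$ is $(\unC^n,d,0)$. For $k\in\Z$, the
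\emph{twist} $\bE\otimes\cK^k$ is the bundle $E\otimes\cK^k$ with the
product connection and the Higgs field $\Phi$.

The \emph{holonomy} of $\bE$ around an oriented, primitive, closed
geodesic $\gamma$ is the monodromy of the equation
$\nabla_{\dot\gamma}\xi+\Phi\xi=0$, where $|\dot\gamma|=1$.

\begin{defn}
Two unitary pairs of the same rank are \emph{trace-equivalent} if their
holonomies around each such $\gamma$ have the same trace. A unitary
pair is \emph{transparent} if it is trace-equivalent to the trivial
pair, that is, if all its holonomies are the identity.
\end{defn}

The geodesic flow of $M$ is transitive. Moreover, for a unitary pair,
$P$ is the derivative along $X$ for a unitary connection on $\pi^*E$:
add $\Phi$ times the contact form to $\pi^*\nabla$. The Liv\v{s}ic
theorem of Ceki\'c--Lefeuvre for unitary cocycles therefore applies
and reads:

\begin{thm}[\cite{CekLef}]\label{th:livsic}
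If $\bE_1$ and $\bE_2$ are trace-equivalent unitary pairs, there is a
smooth unitary isomorphism $u:\pi^*E_1\to\pi^*E_2$ with
$P_2\circ u=u\circ P_1$.
\end{thm}

The converse is clear, since such a $u$ conjugates the holonomies. Note
that $P_2\circ u=u\circ P_1$ is itself a transport equation $Pu=0$, for
the pair $\Hom(E_1,E_2)$ with Higgs field $u\mapsto\Phi_2u-u\Phi_1$.

\subsection{The spectral parameter}\label{sec:spectral}

Let $\tau$ be the tautological section of $\pi^*T$, so that
$\tau(v)=v$. Then
\begin{equation}\label{eq:tau}
\nabla_X\tau=\nabla_H\tau=0,\qquad \nabla_V\tau=i\tau.
\end{equation}
A section $u$ of $\pi^*E$ has a Fourier series $u=\sum_ku_k$ with
$\nabla_Vu_k=iku_k$. Equivalently, the \emph{$k$-th mode} is
$u_k=a_k\tau^k$ with $a_k\in\Gamma(E\otimes\cK^k)$. We say that $u$ has
\emph{degree at most $d$} if $u_k=0$ for $|k|>d$. By \eqref{eq:tau},
\begin{equation}\label{eq:modes}
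P(a\tau^k)=(\nabla^{0,1}_va)\tau^k+(\Phi a)\tau^k+(\nabla^{1,0}_va)\tau^k,
\end{equation}
where the three terms lie in modes $k-1$, $k$ and $k+1$. In particular,
$P$ determines $\nabla$ and $\Phi$.

If we write $v=\lambda e$, for a local unit section $e$ of $T$, then
$\nabla_v+\Phi$ becomes
$\lambda^{-1}\nabla^{0,1}_e+\Phi+\lambda\nabla^{1,0}_e$. Thus $\lambda$
plays the part of a spectral parameter. Taking the lowest mode in
\eqref{eq:modes}, we obtain:

\begin{lemma}\label{th:lowest}
Suppose that $u_j=0$ for all $j<k$ and that $(Pu)_{k-1}=0$. Then
$u_k=a\tau^k$ with $a$ a holomorphic section of $E\otimes\cK^k$.
\end{lemma}

\section{Twistor space and the finite degree theorem}

In this section, pairs need not be unitary. We shall extend solutions
of the transport equation from $|\lambda|=1$ to the disc $|\lambda|<1$,
with at worst a pole at the origin.

\subsection{The transport twistor space}

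We first recall the construction of \cite{BohPat23}. Let
$Z=\{v\in TM:|v|<1\}$, write $\pi$ also for its projection and identify
$M$ with the zero section. The map $(v,s)\mapsto e^{-s}v$ identifies
$SM\times(0,\infty)$ with $Z\setminus M$, and $SM$ is the boundary
$s=0$. Define complex vector fields by
\begin{equation*}
L=\cosh s\,X+i\sinh s\,H,\qquad W=V+i\del_s.
\end{equation*}
From \eqref{eq:structure}, we get $[W,L]=0$.

Write points of $Z$ as $\lambda e$ and let $\zeta$ be the horizontal
lift of $\frac12(e-iJe)$. Then
\begin{equation}\label{eq:local}
\lambda L=\bar\zeta+\lambda^2\zeta,\qquad
W=-2i\bar\lambda\,\del_{\bar\lambda}.
\end{equation}
Thus the span of $L$ and $W$ extends across $M$ as the span of
$\bar\zeta+\lambda^2\zeta$ and $\del_{\bar\lambda}$. This distribution
is involutive, by continuity, and meets its conjugate trivially since
$|\lambda|<1$. By the Newlander--Nirenberg theorem, it is the
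$(0,1)$-tangent bundle of a complex structure on $Z$. The fibres of
$\pi$ are complex discs with coordinate $\lambda$, while $M$, with its
own complex structure, is a complex curve with normal bundle of degree
$-\kappa$.

\begin{lemma}\label{th:curves}
The only irreducible compact complex curve in $Z$ is $M$.
\end{lemma}
\begin{proof}
Let $C$ be another. Since $Z$ retracts onto $M$, we have $[C]=d[M]$ in
$H_2(Z,\Z)$, where $d$ is the intersection number of $C$ with any
fibre. Choosing a fibre that meets $C$, we see that $d>0$. Then
$C\cdot M=-d\kappa<0$, which is impossible for distinct irreducible
curves.
\end{proof}

A pair $\bE$ defines a $\delb$-operator on $\pi^*E\to Z$ by
\begin{equation}\label{eq:dbar}
\delb_L=\nabla_L+\Phi,\qquad \delb_W=\nabla_W.
\end{equation}
This is smooth across $M$, by \eqref{eq:local}. The two operators in
\eqref{eq:dbar} commute, because $[W,L]=0$, the field $W$ is vertical
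and $\nabla,\Phi$ are pulled back from $M$. We therefore have a
holomorphic vector bundle $\cE\to Z$. Its restriction to $M$ is
$(E,\nabla^{0,1})$, while $\delb_L=P$ at $s=0$.

We write $\cT$ for the line bundle so obtained from $T$ with zero Higgs
field. The tautological section $\tau=\lambda e$ is a holomorphic
section of $\cT$ with a simple zero along $M$.

\subsection{Pseudoconvexity}

The complex structure degenerates at $s=0$, so we work with a frame
adapted to the degeneration. On the \emph{collar} $SM\times(0,1]$, set
$t=\tanh s$ and
\begin{equation*}
e_1=X,\qquad e_2=tH,\qquad e_3=tV,\qquad e_4=t\del_s.
\end{equation*}
The $(0,1)$-vectors are spanned by $Y:=e_1+ie_2=L/\cosh s$ and
$tW=e_3+ie_4$. Thus the \emph{collar metric}, for which the $e_j$ are
orthonormal, is Hermitian. Its volume form is
$t^{-3}ds\,d\mathrm{vol}_{SM}$, and the boundary is at infinite
distance since $\int_0^1ds/t=\infty$.

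\begin{lemma}\label{th:bounded}
Let $\bE$ be a pair and give $\cE$ the pull-back of any Hermitian
metric on $E$. Then the Chern curvature of $\cE$ is bounded with
respect to the collar metric.
\end{lemma}
\begin{proof}
The $e_j$ are smooth on the compact manifold $SM\times[0,1]$ and so are
their structure functions:
\begin{gather*}
[e_1,e_2]=Ke_3,\qquad [e_3,e_1]=e_2,\qquad [e_2,e_3]=t^2e_1,\\
[e_4,e_1]=0,\qquad [e_4,e_2]=(1-t^2)e_2,\qquad [e_4,e_3]=(1-t^2)e_3.
\end{gather*}
Write $\nabla=\nabla^0+A$ with $\nabla^0$ unitary. The Chern connection
is $\pi^*\nabla^0+B$, where $B=a-a^*$ and $a$ is the $(0,1)$-form with
\begin{equation*}
a(Y)=\pi^*A(Y)+\Phi/\cosh s,\qquad a(W)=0.
\end{equation*}
Hence each $B(e_j)$ is smooth on $SM\times[0,1]$. The same then holds
for the components of the curvature,
\begin{equation*}
\pi^*R^{\nabla^0}(e_j,e_k)+\nabla^0_{e_j}B(e_k)-\nabla^0_{e_k}B(e_j)
-B([e_j,e_k])+[B(e_j),B(e_k)],
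\end{equation*}
which are therefore bounded.
\end{proof}

The Anosov condition now enters through Lemma~\ref{th:h}.

\begin{prop}\label{th:levi}
Set $\varphi=-\log(th)$ on the collar. For $s$ sufficiently small,
$i\del\delb\varphi$ is positive and defines a metric uniformly
equivalent to the collar metric.
\end{prop}
\begin{proof}
For fields $A,B$ of type $(0,1)$, the Levi form of $\varphi$ is
\begin{equation*}
\cL(A,B)=\del\delb\varphi(\bar A,B)
=\bar AB\varphi-[\bar A,B]^{0,1}\varphi.
\end{equation*}
From \eqref{eq:structure} and $\del_st=1-t^2$, we have
\begin{equation*}
[\bar Y,Y]=2itKV,\qquad [\bar W,Y]=(2-t^2)H-itX,\qquad [\bar W,W]=0.
\end{equation*}
Since $X^{0,1}=Y/2$, $H^{0,1}=Y/(2it)$ and $V^{0,1}=W/2$, it follows
that
\begin{equation*}
[\bar Y,Y]^{0,1}=itKW,\qquad [\bar W,Y]^{0,1}=-iY/t.
\end{equation*}
Therefore
\begin{align*}
\cL(Y,Y)&=X^2\varphi+t^2H^2\varphi+tK\del_s\varphi,\\
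\cL(tW,Y)&=t\bar WY\varphi+iY\varphi,\\
\cL(tW,tW)&=t^2(V^2\varphi+\del_s^2\varphi).
\end{align*}
Now $\varphi=w-\log t$, where $w=-\log h$ is independent of $s$. Thus
$Y\varphi=Xw+itHw$, $t\del_s\varphi=t^2-1$ and
$t^2\del_s^2\varphi=1-t^4$. In the frame $Y,tW$, the matrix of $\cL$ is
then
\begin{equation*}
\begin{pmatrix}X^2w-K&-iXw\\ iXw&1\end{pmatrix}+O(t),
\end{equation*}
uniformly on $SM$. The leading matrix has determinant
\begin{equation*}
X^2w-(Xw)^2-K=-(X^2h+Kh)/h>0
\end{equation*}
and so is positive definite. The result follows since $SM$ is compact.
\end{proof}

Extend $\varphi$ smoothly over $Z$. It is an exhaustion which is
strictly plurisubharmonic off a compact set. We may therefore apply the
solution of the Levi problem:

\begin{thm}[\cite{Gra62,Nar62}]\label{th:grauert}
Suppose that a complex manifold has a smooth exhaustion which is
strictly plurisubharmonic off a compact set. Then global holomorphic
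functions provide local coordinates at each point that lies on no
irreducible compact analytic subset of positive dimension.
\end{thm}

By Lemma~\ref{th:curves}, this conclusion holds at every point of
$Z\setminus M$.

\begin{prop}\label{th:kahler}
There are a complete K\"ahler form $\omega$ on $Z$ and a Hermitian
metric on $\cT$ with curvature $i\Theta_{\cT}=-\omega$ such that, for
small $s$:
\begin{enumerate}
\item $\omega$ is uniformly equivalent to the collar metric;
\item the metric on $\cT$ is uniformly equivalent to $t^{-c}$ times the
pull-back metric, for some constant $c>0$.
\end{enumerate}
\end{prop}
\begin{proof}
We begin near $M$. Since $\kappa>0$, there is $\rho\in C^\infty(M)$ for
which $e^{-\rho}|\cdot|^2$ is a metric of positive curvature on $\cK$.
Let $\psi_0$ be a compactly supported function on $Z$, equal to
$\rho\circ\pi+c_0|\tau|^2$ near $M$. Multiply the pull-back metric on
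$\cT^{-1}$ by $e^{-\psi_0}$ and let $\omega_0$ be $i$ times the
curvature of the result. Along $M$, the form $i\del\delb|\tau|^2$ is
semi-positive with kernel $TM$, while $\omega_0$ is positive on $TM$.
For large $c_0$, it follows that $\omega_0$ is positive on a relatively
compact open neighbourhood $U$ of $M$. By Lemma~\ref{th:bounded},
$\omega_0$ is bounded on the collar.

Next, choose $a$ so large that $\overline U\subset\{\varphi<a\}$ and
$\varphi$ is strictly plurisubharmonic on $\{\varphi\geq a\}$. By
Theorem~\ref{th:grauert} and compactness, there are finitely many
holomorphic functions $f_j$ on $Z$ with $\sum|f_j|^2$ strictly
plurisubharmonic on $\{\varphi\leq a+1\}\setminus U$. Let $\chi$ be a
compactly supported function equal to $1$ near $\{\varphi\leq a+1\}$.
Let $\vartheta$ be a smooth convex function with $\vartheta=0$ on
$(-\infty,a]$, $\vartheta'>0$ on $(a,\infty)$ and $\vartheta'=1$ on
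$[a+1,\infty)$. For small $\epsilon>0$, the function
\begin{equation*}
\psi=\vartheta\circ\varphi+\epsilon\chi\sum|f_j|^2
\end{equation*}
is plurisubharmonic on $Z$ and strictly so on $Z\setminus U$. Moreover,
$\psi-\varphi$ is constant off a compact set.

In view of Proposition~\ref{th:levi}, the form
$\omega=\omega_0+c\,i\del\delb\psi$ is positive everywhere and
satisfies (1), once $c$ is large. In particular, it is complete.
Finally, $e^{\psi_0+c\psi}$ times the pull-back metric on $\cT$ has
curvature $-\omega$ and satisfies (2).
\end{proof}

\subsection{Extension from the boundary}

We use the $L^2$ existence theorem of Andreotti--Vesentini in the
following form, where $\Lambda$ is the adjoint of $\omega\wedge\cdot$.

\begin{thm}[{\cite{AndVes65}, \cite[Chapter~VIII, \S4]{Dem}}]
\label{th:av}
Let $\cF$ be a Hermitian holomorphic vector bundle over a complete
K\"ahler manifold. Suppose that $[i\Theta_{\cF},\Lambda]\geq1$
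pointwise on $\cF$-valued $(0,1)$-forms. Then every $\delb$-closed
$L^2$ form of this type is $\delb w$ for an $L^2$ section $w$ of $\cF$.
\end{thm}

By ellipticity, $w$ is smooth when $\delb w$ is. We can now prove the
finite degree theorem.

\begin{thm}\label{th:finite}
Let $\bE$ be any pair over an Anosov surface. There is an integer
$m_0$, depending only on $M$ and $\bE$, with the following property: if
$u$ is a smooth section of $\pi^*E\to SM$ and $Pu$ has degree at most
$d$, then $u$ has degree at most $\max(d,m_0)$.
\end{thm}
\begin{proof}
Give $\cE$ a pull-back metric and give $Z$ and $\cT$ the metrics of
Proposition~\ref{th:kahler}. The bundle $\cF=\cE\otimes\cT^m$ has
$i\Theta_{\cF}=i\Theta_{\cE}-m\omega$. Since $\dim_\C Z=2$, we have
$[\omega,\Lambda]=-1$ on $(0,1)$-forms, so that
\begin{equation*}
[i\Theta_{\cF},\Lambda]=m+[i\Theta_{\cE},\Lambda].
\end{equation*}
The last term is bounded on $Z$, by Lemma~\ref{th:bounded}. Thus there
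is $m_0\geq0$ such that Theorem~\ref{th:av} applies to $\cF$ for all
$m\geq m_0$. Take $m=\max(d,m_0)$.

Write $f=Pu=\sum_{|k|\leq d}a_k\tau^k$. The same formula defines a
section $\tilde f=\sum e^{-ks}f_k$ over $Z\setminus M$ with
$\nabla_W\tilde f=0$, and $\tau^m\tilde f$ is a smooth section of $\cF$
over $Z$. Define an $\cF$-valued $(0,1)$-form $\eta$ by
\begin{equation*}
\eta(L)=\tau^m\tilde f,\qquad \eta(W)=0.
\end{equation*}
This is smooth on $Z$, by \eqref{eq:local}. It is $\delb$-closed
because $[W,L]=0$ and $\nabla_W(\tau^m\tilde f)=0$.

By Borel's lemma, there is a smooth section $\tilde u$ over
$SM\times[0,\infty)$, vanishing for $s\geq1$, with
\begin{equation*}
\del_s^j\tilde u_{|s=0}=(i\nabla_V)^ju,\qquad j\geq0.
\end{equation*}
Then $\delb_W\tilde u$ vanishes to infinite order at $s=0$. So does
$y=\delb_L\tilde u-\tilde f$. Indeed,
$\delb_Wy=\delb_L\delb_W\tilde u$ vanishes to infinite order, whence
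\begin{equation*}
\del_s^jy_{|s=0}=(i\nabla_V)^jy_{|s=0}=(i\nabla_V)^j(Pu-f)=0.
\end{equation*}
Consequently, $\delb(\tau^m\tilde u)-\eta$ is a smooth, $\delb$-closed
form on $Z$ whose values on $Y$ and $tW$ are $O(t^N)$ for every $N$.
The metric on $\cF$ and the volume form grow only like powers of $1/t$,
so this form is in $L^2$. Theorem~\ref{th:av} gives a smooth $L^2$
section $w$ of $\cF$ with
\begin{equation*}
\delb(\tau^m\tilde u-w)=\eta.
\end{equation*}

Since $\eta$ vanishes on the fibres of $\pi$, the section
$\tau^m\tilde u-w$ is holomorphic on each of these discs. Its
restriction to any level $SM\times\{s\}$ therefore has no negative
Fourier modes. On the other hand, with norms taken in the pull-back
metric,
\begin{equation*}
\int_0^1t^{-mc-3}\,\|w(\cdot,s)\|^2_{L^2(SM)}\,ds<\infty,
\end{equation*}
so that $w(\cdot,s_j)\to0$ in $L^2(SM)$ along some sequence $s_j\to0$.
In the limit, we find that $\tau^mu$ has no negative modes. Thus
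$u_k=0$ for $k<-m$.

Finally, complex conjugation reverses the modes and takes $u$ to a
solution of the transport equation of the conjugate pair
$(\bar E,\bar\nabla,\bar\Phi)$. If we choose $m_0$ large enough for
that pair too, we get $u_k=0$ for $k>m$.
\end{proof}

Once the degree is known to be finite, it can be bounded sharply. This
yields tensor tomography in the presence of a connection and Higgs
field:

\begin{corol}
Let $\bE$ be a pair with $\nabla$ unitary and let $d\geq1$. Suppose
that $E\otimes\cK^{-j}$ and $E^*\otimes\cK^{-j}$ have no non-zero
holomorphic sections for $j\geq d$. If $u$ is smooth and $Pu$ has
degree at most $d$, then $u$ has degree at most $d-1$.
\end{corol}
\begin{proof}
If $u\neq0$, it has a lowest non-zero mode $u_{-j}$, by
Theorem~\ref{th:finite}, and Lemma~\ref{th:lowest} excludes $j\geq d$.
Now apply the same argument to $\bar u$, using $\bar E\cong E^*$.
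\end{proof}

For the trivial pair of rank $1$, this is the theorem of Guillarmou
\cite{Gui17}.

\section{B\"acklund transformations and normal forms}

From now on, all pairs are unitary. We first construct dressing gauges
between pairs and then show that they account for all
trace-equivalences.

\subsection{Simple factors}\label{sec:simple}

Let $F$ be a subbundle of $E$, possibly $0$ or $E$. With respect to
$E=F\oplus F^\perp$, write
\begin{equation*}
\nabla=\begin{pmatrix}\nabla'&-\beta^*\\ \beta&\nabla''\end{pmatrix},
\qquad
\Phi=\begin{pmatrix}\Phi'&-b^*\\ b&\Phi''\end{pmatrix}.
\end{equation*}
Thus $F$ is holomorphic exactly when the $1$-form $\beta$ has type
$(1,0)$. Set $\hat E=F\oplus(F^\perp\otimes\cK)$ and define the
\emph{simple factor}
\begin{equation*}
r_F=\begin{pmatrix}1&0\\0&\tau^{-1}\end{pmatrix}:\pi^*E\to\pi^*\hat E.
\end{equation*}
This is unitary over $SM$. Since $\nabla_X\tau=0$, we have
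\begin{equation}\label{eq:gauge}
r_F\circ P\circ r_F^{-1}=
\begin{pmatrix}\nabla'_X+\Phi'&-q^*\\ q&\nabla''_X+\Phi''\end{pmatrix},
\qquad q=(\beta(v)+b)\otimes\tau^{-1},
\end{equation}
where $\nabla''$ is now coupled to the Levi-Civita connection.

The terms $\beta^{1,0}$, $b$ and $\beta^{0,1}$ contribute to $q$ in
modes $0$, $-1$ and $-2$ respectively. Hence $r_F$ preserves the shape
of the transport operator if and only if $F$ is holomorphic. This is
the counterpart of the criterion in \cite[Section~2.3]{BurQui14}, where
a simple factor creates no pole precisely when its eigenbundle is
parallel at the singular value of the parameter.

For holomorphic $F$, define a section $\hat b$ and a $(0,1)$-form
$\hat\beta$, both with values in $\Hom(F,F^\perp\otimes\cK)$, by
\begin{equation*}
\hat b=\beta(v)\otimes v^{-1},\qquad
\hat\beta(v)=b\otimes v^{-1},\qquad v\in SM.
\end{equation*}
Then \eqref{eq:gauge} is the transport operator of the unitary pair
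$\hat\bE=(\hat E,\hat\nabla,\hat\Phi)$ with
\begin{equation}\label{eq:backlund}
\hat\nabla=
\begin{pmatrix}\nabla'&-\hat\beta^*\\ \hat\beta&\nabla''\end{pmatrix},
\qquad
\hat\Phi=\begin{pmatrix}\Phi'&-\hat b^*\\ \hat b&\Phi''\end{pmatrix}.
\end{equation}

\begin{defn}
We call $\hat\bE$ the \emph{B\"acklund transform of $\bE$ along the
holomorphic subbundle $F$}.
\end{defn}

Clearly, this construction commutes with twisting.

\begin{prop}\label{th:backlund}
Let $\hat\bE$ be the B\"acklund transform of $\bE$ along $F$.
\begin{enumerate}
\item $\hat\bE$, as well as every twist of $\bE$, is trace-equivalent
to $\bE$.
\item The subbundle $\hat F=F^\perp\otimes\cK$ of $\hat E$ is
holomorphic and gives an exact sequence of holomorphic bundles
\begin{equation}\label{eq:exact}
0\to(E/F)\otimes\cK\to\hat E\to F\to0.
\end{equation}
\item The B\"acklund transform of $\hat\bE$ along $\hat F$ is
$\bE\otimes\cK$.
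\end{enumerate}
\end{prop}
\begin{proof}
For (1), the gauges $r_F$ and $\tau^{-k}$ intertwine $P$ with the
transport operators of $\hat\bE$ and $\bE\otimes\cK^k$. For (2), the
form $\hat\beta^*$ has type $(1,0)$, so that $\hat F$ is holomorphic.
The holomorphic structures on $\hat F$ and $\hat E/\hat F$ are given by
the diagonal entries of $\hat\nabla$, and $(F^\perp,\nabla'')$ is
holomorphically isomorphic to $E/F$. For (3), note that
$r_{\hat F}r_F=\tau^{-1}$ and that a pair is determined by its
transport operator.
\end{proof}

\subsection{Reduced pairs}

The \emph{slope} of a non-zero holomorphic bundle over $M$ is its
degree divided by its rank. Each such bundle $E$ has a unique
filtration by holomorphic subbundles whose successive quotients are
semistable with strictly decreasing slopes \cite{HarNar75}. We call
these the \emph{slopes of $E$} and write $\mu_+(E)$ and $\mu_-(E)$ for
the largest and smallest. Thus $\mu_+(E)$ is the largest slope of a
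subbundle and $\mu_-(E)$ the smallest slope of a quotient. We need
three standard facts:
\begin{enumerate}
\item[(a)] For $a\in\R$, some term $E_{\geq a}$ of the filtration has
all slopes at least $a$, while $E/E_{\geq a}$ has all slopes less than
$a$.
\item[(b)] If the slopes of a subbundle and of its quotient all lie in
an interval, then so do those of the whole bundle.
\item[(c)] If $\mu_-(E_1)>\mu_+(E_2)$, every holomorphic bundle map
$E_1\to E_2$ vanishes.
\end{enumerate}
Here the zero bundle has no slopes. Twisting by $\cK^k$ adds $k\kappa$
to each slope.

\begin{defn}
A pair $\bE$ is \emph{reduced} if all the slopes of $E$ lie in
$[0,\kappa)$.
\end{defn}

This is a condition on $\nabla^{0,1}$ alone. The trivial pair is
reduced.

\begin{prop}\label{th:reduce}
Let $\bE$ be a pair. Set $\ell_\pm=\lfloor\mu_\pm(E)/\kappa\rfloor$ and
$N=\ell_+-\ell_-$. There is a reduced pair $\bE^{\mathrm{red}}$ such
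that $N$ B\"acklund transformations take $\bE$ to
$\bE^{\mathrm{red}}\otimes\cK^{\ell_+}$ and $N$ B\"acklund
transformations take $\bE^{\mathrm{red}}\otimes\cK^{\ell_-}$ to $\bE$.
\end{prop}
\begin{proof}
Put $a=\ell_+\kappa$ and $\bE_0=\bE$. Let $\bE_{j+1}$ be the transform
of $\bE_j$ along $F_j=(E_j)_{\geq a}$. We claim that, for
$0\leq j\leq N$, the slopes of $E_j$ lie in
\begin{equation*}
I_j=[(\ell_-+j)\kappa,\,a+\kappa).
\end{equation*}
This holds for $j=0$. If it holds for some $j<N$, the slopes of $F_j$
lie in $[a,a+\kappa)\subset I_{j+1}$. Those of $E_j/F_j$ lie in
$[(\ell_-+j)\kappa,a)$, so those of $(E_j/F_j)\otimes\cK$ lie in
$I_{j+1}$ too. The claim now follows from \eqref{eq:exact} and (b).

Since $I_N=[a,a+\kappa)$, the pair
$\bE^{\mathrm{red}}=\bE_N\otimes\cK^{-\ell_+}$ is reduced. By
Proposition~\ref{th:backlund}(3), $N$ transformations take $\bE_N$ to
$\bE\otimes\cK^N$. Twisting by $\cK^{-N}$ gives the last assertion.
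\end{proof}

In \cite{BurQui14}, products of dressing gauges are identified by
showing that their quotient has no poles and so is constant. Thanks to
Theorem~\ref{th:finite}, the same strategy is available here.

\begin{prop}\label{th:rigid}
Let $\bE_1$ and $\bE_2$ be trace-equivalent pairs with
\begin{equation*}
\mu_+(E_2)-\mu_-(E_1)<\kappa,\qquad \mu_+(E_1)-\mu_-(E_2)<\kappa.
\end{equation*}
Then $\bE_1$ and $\bE_2$ are isomorphic.
\end{prop}
\begin{proof}
Let $u$ be the gauge of Theorem~\ref{th:livsic}. It has finite degree,
by Theorem~\ref{th:finite} applied to $\Hom(E_1,E_2)$. If $u_k$ is its
lowest non-zero mode, Lemma~\ref{th:lowest} gives a non-zero
holomorphic map $E_1\to E_2\otimes\cK^k$. By (c),
$\mu_-(E_1)\leq\mu_+(E_2)+k\kappa$, whence $k\geq0$. Thus $u$ has no
negative modes. The same argument applies to $u^{-1}=u^*$, so that $u$
has no positive modes either. Hence $u$ is the pull-back of a unitary
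isomorphism $E_1\to E_2$. By \eqref{eq:modes}, the equation $Pu=0$ now
says that $\nabla u=0$ and $\Phi_2u=u\Phi_1$.
\end{proof}

\subsection{The holonomy inverse problem}

We arrive at our main theorem.

\begin{thm}\label{th:main}
Let $M$ be an oriented Anosov surface.
\begin{enumerate}
\item Every unitary pair $\bE$ over $M$ is trace-equivalent to a
reduced pair $\bE^{\mathrm{red}}$, which is unique up to isomorphism.
\item For unitary pairs $\bE_1$ and $\bE_2$, the following are
equivalent:
\begin{enumerate}
\item[(i)] $\bE_1$ and $\bE_2$ are trace-equivalent;
\item[(ii)] $\bE_1^{\mathrm{red}}$ and $\bE_2^{\mathrm{red}}$ are
isomorphic;
\item[(iii)] up to isomorphism, $\bE_2$ is obtained from a twist of
$\bE_1$ by finitely many B\"acklund transformations.
\end{enumerate}
\end{enumerate}
\end{thm}
\begin{proof}
Existence in (1) follows from Propositions~\ref{th:reduce} and
\ref{th:backlund}(1). Any two reduced pairs satisfy the inequalities of
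Proposition~\ref{th:rigid}, which gives uniqueness. It also shows that
(i) implies (ii). Given (ii), Proposition~\ref{th:reduce} provides
transformations from $\bE_1$ to a twist of the common reduced pair and
from another twist of that pair to $\bE_2$. Since transformations
commute with twists, we get (iii). Finally, (iii) implies (i) by
Proposition~\ref{th:backlund}(1).
\end{proof}

Taking the reduced pair to be trivial, we obtain from
Proposition~\ref{th:reduce}:

\begin{corol}\label{th:transparent}
A unitary pair $\bE$ over an Anosov surface is transparent if and only
if it is obtained, up to isomorphism, from a twist of the trivial pair
by B\"acklund transformations. At most
$\lfloor\mu_+(E)/\kappa\rfloor-\lfloor\mu_-(E)/\kappa\rfloor$
transformations are needed.
\end{corol}

For example, a holomorphic subbundle of $\unC^n$ is a holomorphic map
from $M$ to a Grassmannian. The corresponding transparent pair has
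$\hat\beta=0$, while $\hat b$ is the differential of that map.

Proposition~\ref{th:rigid} also gives global uniqueness in the
following cases.

\begin{corol}\label{th:unique}
Let $M$ be an oriented Anosov surface.
\begin{enumerate}
\item Two trace-equivalent pairs whose holomorphic bundles are
semistable and of the same degree are isomorphic.
\item A transparent pair whose curvature satisfies
\begin{equation*}
\int_M\|{*R^\nabla}\|_{\mathrm{op}}\,dA<2\pi|\chi(M)|
\end{equation*}
is isomorphic to the trivial pair.
\end{enumerate}
\end{corol}
\begin{proof}
In (1), all the slopes coincide. For (2), let $F$ be a holomorphic
subbundle and $p$ the orthogonal projection onto it. The Chern--Weil
formula gives
\begin{equation*}
2\pi\deg F\leq\int_M\mathrm{trace}(p\,i{*R^\nabla})\,dA,\qquad
2\pi\deg(E/F)\geq\int_M\mathrm{trace}((1-p)\,i{*R^\nabla})\,dA.
\end{equation*}
Thus the slopes of $E$ lie in $(-\kappa,\kappa)$, while the trivial
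pair has the single slope $0$. In both cases,
Proposition~\ref{th:rigid} applies.
\end{proof}

On a fixed Hermitian bundle, the unitary connections with semistable
$\nabla^{0,1}$ form an open dense set \cite{AtiBot83}. So (1) says that
the traces are injective, modulo gauge, on an open dense set of pairs.
The constant in (2) cannot be improved: when $K\leq0$, the Levi-Civita
connection on $\cK$ attains it.

\begin{rem}
In (1), semistability must be asked of both pairs. Indeed, any pair of
rank $n\geq2$ is trace-equivalent to infinitely many non-isomorphic
pairs on the same smooth bundle. To see this, transform along a
subbundle of rank $n-1$, then along a line subbundle $F$, and twist by
$\cK^{-1}$. By \eqref{eq:exact}, the rank and degree are unchanged,
while the result has $\mu_-\leq\deg F-\kappa$. A holomorphic bundle of
rank at least $2$ has line subbundles of arbitrarily negative degree,
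so $\mu_-$ takes infinitely many values.
\end{rem}

\subsection{Transparent connections}

We identify a connection with the pair it defines with $\Phi=0$. A
B\"acklund transform of a connection generally has a non-zero Higgs
field. However, a simple factor which is even in the spectral parameter
keeps us among connections.

Let $\Phi=0$ and let $F$ be holomorphic. If we replace $\tau^{-1}$ by
$\tau^{-2}$ in the definition of $r_F$, the entry $q$ of
\eqref{eq:gauge} becomes $\beta(v)\otimes\tau^{-2}$, which lies in mode
$-1$. We therefore obtain a unitary connection on
$F\oplus(F^\perp\otimes\cK^2)$, which we call the \emph{even B\"acklund
transform along $F$}. Propositions~\ref{th:backlund} and
\ref{th:reduce} hold for connections and even transforms, with the same
proofs, once $\cK$ and $\kappa$ are replaced by $\cK^2$ and $2\kappa$.

The following result extends the classification of \cite{Pat11} to all
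ranks and all oriented Anosov surfaces.

\begin{thm}
A unitary connection of rank $n$ over an Anosov surface is transparent
if and only if it is obtained, up to isomorphism, by finitely many even
B\"acklund transformations from the Levi-Civita connection on
\begin{equation*}
(\cK^{2\ell+1})^{\oplus j}\oplus(\cK^{2\ell})^{\oplus(n-j)},
\end{equation*}
for some $\ell\in\Z$ and $0\leq j\leq n$.
\end{thm}
\begin{proof}
All the connections so obtained are transparent. For the converse, by
the even version of Proposition~\ref{th:reduce}, it suffices to show
that a transparent connection $\bE$ with slopes in $[0,2\kappa)$ is
isomorphic to $\cK^{\oplus j}\oplus\unC^{n-j}$, for some $j$.

Let $\hat\bE$ be the ordinary B\"acklund transform of $\bE$ along
$F=E_{\geq\kappa}$. By \eqref{eq:exact}, its slopes lie in
$[\kappa,2\kappa)$. Thus $\hat\bE\otimes\cK^{-1}$ is reduced and
transparent, and so is trivial by Theorem~\ref{th:main}. In particular,
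$\hat\Phi=0$. From \eqref{eq:backlund}, we get $\beta=0$, so that
$E=F\oplus F^\perp$ is a parallel splitting. Since $b=0$, we also have
$\hat\beta=0$. Hence $F\otimes\cK^{-1}$ and $F^\perp$ are parallel
subbundles of the trivial connection on $\hat E\otimes\cK^{-1}$ and so
are themselves trivial. We conclude that $F\cong\cK^{\oplus j}$ and
$F^\perp\cong\unC^{n-j}$, as Hermitian bundles with connection.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AndVes65}
A. Andreotti and E. Vesentini, \emph{Carleman estimates for the
Laplace--Beltrami equation on complex manifolds}, Publ. Math. Inst.
Hautes \'Etudes Sci. \textbf{25} (1965), 81--130.

\bibitem{AtiBot83}
M. F. Atiyah and R. Bott, \emph{The Yang--Mills equations over Riemann
surfaces}, Philos. Trans. Roy. Soc. London Ser. A \textbf{308} (1983),
523--615.

\bibitem{BohLefPat24}
J. Bohr, T. Lefeuvre and G. P. Paternain, \emph{Invariant distributions
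and the transport twistor space of closed surfaces}, J. London Math.
Soc. \textbf{109} (2024).

\bibitem{BohPat23}
J. Bohr and G. P. Paternain, \emph{The transport Oka--Grauert principle
for simple surfaces}, J. \'Ec. polytech. Math. \textbf{10} (2023),
727--769.

\bibitem{BurQui14}
F. E. Burstall and A. C. Quintino, \emph{Dressing transformations of
constrained Willmore surfaces}, Comm. Anal. Geom. \textbf{22} (2014),
469--518.

\bibitem{BurRaw90}
F. E. Burstall and J. H. Rawnsley, \emph{Twistor theory for Riemannian
symmetric spaces}, Lecture Notes in Math. 1424, Springer, 1990.

\bibitem{CekLef}
M. Ceki\'c and T. Lefeuvre, \emph{The holonomy inverse problem}, J.
Eur. Math. Soc. \textbf{27} (2025); arXiv:2105.06376.

\bibitem{Dem}
J.-P. Demailly, \emph{Complex analytic and differential geometry},
Institut Fourier, Grenoble, 2012.

\bibitem{Ebe73}
P. Eberlein, \emph{When is a geodesic flow of Anosov type? I}, J.
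Differential Geom. \textbf{8} (1973), 437--463.

\bibitem{Gra62}
H. Grauert, \emph{\"Uber Modifikationen und exzeptionelle analytische
Mengen}, Math. Ann. \textbf{146} (1962), 331--368.

\bibitem{Gui17}
C. Guillarmou, \emph{Invariant distributions and X-ray transform for
Anosov flows}, J. Differential Geom. \textbf{105} (2017), 177--208.

\bibitem{GuiPatSalUhl16}
C. Guillarmou, G. P. Paternain, M. Salo and G. Uhlmann, \emph{The X-ray
transform for connections in negative curvature}, Comm. Math. Phys.
\textbf{343} (2016), 83--127.

\bibitem{GuiKaz80}
V. Guillemin and D. Kazhdan, \emph{Some inverse spectral results for
negatively curved $2$-manifolds}, Topology \textbf{19} (1980),
301--312.

\bibitem{HarNar75}
G. Harder and M. S. Narasimhan, \emph{On the cohomology groups of
moduli spaces of vector bundles on curves}, Math. Ann. \textbf{212}
(1975), 215--248.

\bibitem{Kli74}
W. Klingenberg, \emph{Riemannian manifolds with geodesic flow of Anosov
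type}, Ann. of Math. \textbf{99} (1974), 1--13.

\bibitem{KohRos65}
J. J. Kohn and H. Rossi, \emph{On the extension of holomorphic
functions from the boundary of a complex manifold}, Ann. of Math.
\textbf{81} (1965), 451--472.

\bibitem{Lan75}
S. G. Langton, \emph{Valuative criteria for families of vector bundles
on algebraic varieties}, Ann. of Math. \textbf{101} (1975), 88--110.

\bibitem{LeBMas02}
C. LeBrun and L. J. Mason, \emph{Zoll manifolds and complex surfaces},
J. Differential Geom. \textbf{61} (2002), 453--535.

\bibitem{Nar62}
R. Narasimhan, \emph{The Levi problem for complex spaces. II}, Math.
Ann. \textbf{146} (1962), 195--216.

\bibitem{Pat09}
G. P. Paternain, \emph{Transparent connections over negatively curved
surfaces}, J. Mod. Dyn. \textbf{3} (2009); arXiv:0809.4360.

\bibitem{Pat11}
G. P. Paternain, \emph{B\"acklund transformations for transparent
connections}, J. Reine Angew. Math. \textbf{658} (2011);
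arXiv:0905.1598.

\bibitem{Pat12}
G. P. Paternain, \emph{Transparent pairs}, J. Geom. Anal. \textbf{22}
(2012); arXiv:1012.0492.

\bibitem{PatSal23}
G. P. Paternain and M. Salo, \emph{Carleman estimates for geodesic
X-ray transforms}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{56} (2023).

\bibitem{PatSalUhl14}
G. P. Paternain, M. Salo and G. Uhlmann, \emph{Spectral rigidity and
invariant distributions on Anosov surfaces}, J. Differential Geom.
\textbf{98} (2014), 147--181.

\bibitem{TerUhl00}
C.-L. Terng and K. Uhlenbeck, \emph{B\"acklund transformations and loop
group actions}, Comm. Pure Appl. Math. \textbf{53} (2000), 1--75.

\bibitem{Uhl89}
K. Uhlenbeck, \emph{Harmonic maps into Lie groups (classical solutions
of the chiral model)}, J. Differential Geom. \textbf{30} (1989), 1--50.

\bibitem{Val88}
G. Valli, \emph{On the energy spectrum of harmonic $2$-spheres in
unitary groups}, Topology \textbf{27} (1988), 129--136.

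\end{thebibliography}

\end{document}
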